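\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Y{\mathcal Y}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\I{\mathcal I}
\def\X{\mathcal X}
\def\cS{\mathcal S}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\Ein{\mathsf E}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title{Big bang singularities with branching Kasner exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

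\begin{abstract}
Let $\Y$ be a closed manifold of dimension $n\geq2$ carrying smooth data on a big bang singularity for the Einstein--scalar field equations. The Kasner exponents are assumed to be less than $1$, but their multiplicities may vary arbitrarily. We prove that the data have a Gaussian development if and only if they satisfy the asymptotic constraints and certain components of a Nijenhuis tensor vanish, and that the development is unique. For $n=3$ this confirms an expectation of Ringstr\"om and settles the case of colliding exponents left open by Fournodavlos and Luk. As an application we obtain vacuum deformations of the Schwarzschild singularity that depend on a free smooth function of three variables.
\end{abstract}

\maketitle

\section{Introduction}

A quiescent big bang singularity can be regarded as a boundary of spacetime, and the leading coefficients of the metric there as boundary values. The idea goes back to Lifshitz and Khalatnikov \cite{LK}. Ringstr\"om \cite{Rin} gave it an invariant form and proposed to parametrize quiescent solutions of Einstein's equations by their data on the singularity. Large classes of solutions do induce such data (Franco-Grisales and Ringstr\"om \cite{FGR}, building on Fournodavlos, Rodnianski and Speck \cite{FRS} and on Oude Groeniger, Petersen and Ringstr\"om \cite{OPR}). This paper concerns the opposite direction: which data come from a solution, and do they determine it?

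The model is the Kasner solution
\begin{equation*}
g=-dt^2+\sum_{a=1}^n t^{2p_a}\,\omega^a\otimes\omega^a,\qquad \varphi=\Psi\log t+\Phi,
\end{equation*}
where $\omega^a=dy^a$ and the constants satisfy $\sum p_a=\sum p_a^2+\Psi^2=1$. Now let $p_a$, $\omega^a$, $\Phi$ and $\Psi$ depend on the point $y$ of a manifold $\Y$. The structure functions $\gamma^a_{bc}$ of the coframe enter the rescaled equations multiplied by $t^{1+p_a-p_b-p_c}$, so the formula can be expected to approximate a solution only if $\gamma^a_{bc}$ vanishes where this exponent is not positive. In the subcritical case, when all such exponents with $b\neq c$ are positive, this is no restriction. In vacuum with $n=3$ the smallest exponent is always negative, unless the model is flat, and the condition is $\omega^1\wedge d\omega^1=0$.

Invariantly, the $p_a$ are the eigenvalues of an endomorphism $K$ of $T\Y$, selfadjoint with respect to a metric $H$. Where two eigenvalues meet they need not be differentiable, the $\omega^a$ need not be continuous, and the $\gamma^a_{bc}$ lose their meaning. Such branching occurs near the most familiar singularities. The Friedmann solutions have all exponents equal. The Schwarzschild singularity has exponents $(-\frac13,\frac23,\frac23)$, and since the $2$-sphere has no line field, no small perturbation of its data separates the last two everywhere.

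For real analytic subcritical data, solutions were constructed by Andersson and Rendall \cite{AR} and by Damour, Henneaux, Rendall and Weaver \cite{DHRW}, who allow multiple eigenvalues; see also Klinger \cite{Kl} for analytic vacuum solutions with $n=3$. The first construction with neither analyticity nor symmetry is due to Fournodavlos and Luk \cite{FL}, in vacuum on $\mathbb T^3$. Athanasiou and Fournodavlos \cite{AF} localized it, and Franco-Grisales \cite{FG} proved existence and uniqueness on any closed $3$-manifold, with a scalar field and a potential. These three papers assume $n=3$ and $p_1<p_2<p_3<1$ everywhere. The case in which the exponents $(-\frac13,\frac23,\frac23)$ are attained is singled out as open in \cite[Remark 1.6]{FL}. Ringstr\"om \cite[Remark 26]{Rin} formulated a condition under which he expected existence for $n=3$ without distinctness.

We remove both the distinctness hypothesis and the restriction on the dimension. The vanishing of structure functions is replaced by a pointwise condition on the Nijenhuis tensor of $K$, which makes sense for all multiplicities and reduces to Ringstr\"om's when $n=3$. Together with the constraints it is necessary and sufficient for existence, and the solution is unique. As in \cite{FL,FG}, we exclude the flat exponents $(0,\dotsc,0,1)$ and work with Gaussian foliations.

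Our treatment of branching resembles the construction of the kernel bundle by Krainer and Mendoza \cite{KM}, which was designed for elliptic wedge operators. One does not follow individual indicial roots. All roots inside a contour are kept together in a single meromorphic function, which is smooth in $y$ on the contour whatever happens inside.

\medskip
Section~\ref{sec-SetUp} fixes the equations and the notion of development, and Section~\ref{sec-Main} states the result, Theorem~\ref{Main}.

In Section~\ref{sec-Frames} we use kernel bundles to turn pointwise spectral information into estimates with all derivatives; we also construct frames and invert the indicial operator of the evolution equations. Only the finite-dimensional case of \cite{KM} is needed, where it comes down to the total projections of perturbation theory \cite{Kato}. Frames adapted to clusters of eigenvalues already appear in \cite{AR,DHRW}.

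The central estimate is in Section~\ref{sec-Curvature}. It shows that the Nijenhuis condition makes the Ricci endomorphism negligible on a class of metrics that is stable under iteration. This class encodes, without reference to eigenvectors, the off-diagonal decay used in \cite{FL,FG}. Section~\ref{sec-Formal} solves the equations to infinite order and Section~\ref{sec-Existence} removes the error. The division into these two steps is that of \cite{FL}. For the second we use a wave gauge based on the approximate solution, as Hintz \cite{Hintz} does for asymptotically de Sitter metrics. Necessity and uniqueness are proved in Section~\ref{sec-Necessity}; for distinct eigenvalues, results of this kind are in \cite{Rin,FG}. Section~\ref{sec-Example} treats the Schwarzschild singularity.

\section{Set up}\label{sec-SetUp}

Let $\Y$ be a closed manifold of dimension $n\geq2$ and let $V\in C^\infty(\R)$. We consider the equations
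\begin{equation}\label{Einstein}
\Ein(g,\varphi):=\Ric(g)-d\varphi\otimes d\varphi-\tfrac{2}{n-1}V(\varphi)g=0,\qquad \Box_g\varphi=V'(\varphi)
\end{equation}
on $(0,T)\times\Y$. All objects are smooth and are regarded as germs at $t=0$, so $T<1$ may be decreased without comment.

By \emph{data} we mean a Riemannian metric $H$ on $\Y$, an $H$-selfadjoint endomorphism $K$ of $T\Y$ with $\tr K=1$, and two functions $\Phi$, $\Psi$ on $\Y$. We assume throughout that $|V^{(k)}(x)|\leq C_ke^{\kappa|x|}$ for some $\kappa\geq0$ and all $k$, and that
\begin{equation}\label{Standing}
\eps_0:=\min\big\{1-\max_y\max\spec K_y,\ 1-\tfrac\kappa2\max|\Psi|\big\}>0.
\end{equation}
A constant $V$ is a cosmological constant and allows $\kappa=0$. We write $D$ for the Levi-Civita connection of $H$ and $f^T$ for the $H$-adjoint of an endomorphism. Metrics on $\Y$ are identified with endomorphisms by means of $H$.

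Let $X_0=t\partial_t$ and $\dot f=X_0f$. A $t$-dependent tensor field $f$ on $\Y$ belongs to $\A^\alpha_r$ if
\begin{equation*}
\sup_\Y|X_0^jD^kf|=O(t^\beta)\quad\text{for all } j\leq r,\ k\geq0,\ \beta<\alpha.
\end{equation*}
We set $\A^\alpha=\bigcap_r\A^\alpha_r$ and call the elements of $\bigcap_\alpha\A^\alpha$ \emph{flat}. Exponents add under products, and $\log t\in\A^0$. If $\alpha>0$ and $c\geq0$, then $X_0+c$ is a bijection of $\A^\alpha$, with inverse $f\mapsto\int_0^t(\tau/t)^cf(\tau)\,d\tau/\tau$.

For a metric $g=-dt^2+h(t)$ let $W=\frac12h^{-1}\partial_th$ be the Weingarten map and $\theta=\tr W$ the mean curvature. Where $\theta>0$, the expansion normalized quantities are
\begin{equation*}
\cK=\theta^{-1}W,\qquad \cH=h\,\theta^{2\cK},\qquad \Psi_t=\theta^{-1}\partial_t\varphi,\qquad \Phi_t=\varphi+\Psi_t\log\theta.
\end{equation*}
As a bilinear form, $\cH=h(\theta^{\cK}\cdot,\theta^{\cK}\cdot)$. The following is the locally Gaussian development of \cite{FG}.

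\begin{definition}
A \emph{development} of the data, with rate $\delta>0$, is a solution of \eqref{Einstein} with $g=-dt^2+h(t)$ such that $\theta>0$, $\theta\to\infty$ as $t\to0$, and $\cH-H$, $\cK-K$, $\Phi_t-\Phi$, $\Psi_t-\Psi$ belong to $\A^\delta_0$.
\end{definition}

We record the standard splitting of \eqref{Einstein} for such metrics. Put $A=tW$, so that $\dot h=2hA$. Let $\rho=\Ein(\partial_t,\partial_t)$, let $J$ be the restriction of $\Ein(\partial_t,\cdot)$ to $T\Y$, and let $\Ein^\sharp$ be the spatial part of $\Ein$ with one index raised by $h$. With $d$ the spatial differential,
\begin{align}
t^2\Ein^\sharp&=\dot A+(\tr A-1)A+\cR_1,\label{Evol1}\\
t^2(V'(\varphi)-\Box_g\varphi)&=\ddot\varphi+(\tr A-1)\dot\varphi+\cR_2,\label{Evol2}\\
t^2\rho&=\tr A-\tr\dot A-\tr A^2-\dot\varphi^2+\tfrac2{n-1}t^2V(\varphi),\label{Ray}\\
tJ&=\Div_hA-d\tr A-\dot\varphi\,d\varphi,\label{Mom}
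\end{align}
where
\begin{equation*}
\cR_1=t^2\big(\Ric(h)^\sharp-\grad_h\varphi\otimes d\varphi-\tfrac2{n-1}V(\varphi)\big),\qquad
\cR_2=t^2\big(V'(\varphi)-\Delta_h\varphi\big).
\end{equation*}
Adding \eqref{Ray} to the trace of \eqref{Evol1} shows that solutions satisfy
\begin{equation}\label{Ham}
t^2\Scal(h)=\tr A^2-(\tr A)^2+\dot\varphi^2+t^2|d\varphi|_h^2+2t^2V(\varphi).
\end{equation}

\section{The data of a development}\label{sec-Main}

The Nijenhuis tensor of $K$ is
\begin{equation*}
N_K(X,Y)=[KX,KY]-K[KX,Y]-K[X,KY]+K^2[X,Y].
\end{equation*}

\begin{definition}
Let $0<\eps\leq\eps_0$. The data are \emph{$\eps$-quiescent} if, for every $y\in\Y$ and all eigenvectors $Z,X,Y$ of $K_y$ with respective eigenvalues $p,p',p''$,
\begin{equation*}
1+p-p'-p''<\eps\implies H(N_K(X,Y),Z)=0.
\end{equation*}
\end{definition}

The condition becomes weaker as $\eps$ decreases. By \eqref{Standing},
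\begin{equation}\label{Separated}
1+p-p'-p''<\eps\implies p<p'\ \text{ and }\ p<p''.
\end{equation}

\begin{theorem}\label{Main}
Let $(H,K,\Phi,\Psi)$ be data satisfying \eqref{Standing} and let $0<\eps\leq\eps_0$. A development with rate $2\eps$ exists if and only if the data are $\eps$-quiescent and
\begin{equation}\label{Constraints}
\tr K^2+\Psi^2=1,\qquad \Div_HK=\Psi\,d\Phi.
\end{equation}
It then has the form
\begin{equation}\label{Ansatz}
h=t^{2K}e^{2u},\qquad \varphi=\Psi\log t+\Phi+\psi
\end{equation}
with $u,\psi\in\A^{2\eps}$. Any two developments of the same data, whatever their rates, coincide near $t=0$.
\end{theorem}

Thus the data that have a development are exactly those that satisfy \eqref{Constraints} and are $\eps$-quiescent for some $\eps$. Under \eqref{Constraints}, the restriction on $K$ in \eqref{Standing} excludes only the exponents $(0,\dotsc,0,1)$. If $V$ is constant and $\Phi=\Psi=0$, then uniqueness applied to $(g,\pm\varphi)$ gives $\varphi=0$, so the vacuum equations are included.

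The proof takes up Sections~\ref{sec-Frames} to~\ref{sec-Necessity}, in which $\eps\in(0,\eps_0]$ is fixed.

\section{Frames}\label{sec-Frames}

Let $L$ be a selfadjoint endomorphism of a tensor bundle over $\Y$. Let $\Omega\subset\C$ be a disc with real center whose boundary does not meet $\spec L_{y_0}$. For $y$ near $y_0$, the kernel bundle \cite{KM} of the family $\sigma-L_y$ over $\Omega$ has as fiber the singular parts of those meromorphic $\phi$ for which $(\sigma-L_y)\phi$ is holomorphic in $\Omega$. These are the functions $(\sigma-L_y)^{-1}v$ with $v$ in the range of
\begin{equation*}
\Pi_y=\frac1{2\pi i}\oint_{\partial\Omega}(\sigma-L_y)^{-1}\,d\sigma.
\end{equation*}
This is the sum of the eigenprojections for the eigenvalues in $\Omega$, and the formula shows that it is smooth in $y$. For $v$ in its range,
\begin{equation}\label{Mellin}
t^{sL_y}v=\frac1{2\pi i}\oint_{\partial\Omega}t^{s\sigma}(\sigma-L_y)^{-1}v\,d\sigma,\qquad s\in\R.
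\end{equation}

\begin{lemma}\label{Pointwise}
Let $v$ be a smooth section such that, for each $y$, $v(y)$ is a sum of eigenvectors of $L_y$ with eigenvalues at least $\alpha$. Then $t^Lv\in\A^\alpha$. If $v$ is defined on an open set, the conclusion holds over its compact subsets.
\end{lemma}

\begin{proof}
Given $y_0$ and $\beta<\alpha$, choose $\Omega\subset\{\operatorname{Re}\sigma>\beta\}$ containing $[\alpha,\max|L|]$, with boundary disjoint from $\spec L_{y_0}$. Near $y_0$ we have $\Pi v=v$, and $(\sigma-L)^{-1}v$ is smooth in $y$ for $\sigma\in\partial\Omega$. Differentiating \eqref{Mellin} under the integral shows that every derivative is $O(t^\beta)$ near $y_0$. Now use compactness.
\end{proof}

In particular $t^{1-K}\in\A^{\eps}$ and $t^{2-2K}\in\A^{2\eps}$.

Fix $y_0$ and surround the distinct eigenvalues $q$ of $K_{y_0}$ by disjoint discs. Near $y_0$ the corresponding kernel bundles split $T\Y$ into smooth, mutually orthogonal, $K$-invariant subbundles $\mathscr K_q$. Choose an orthonormal frame $E_1,\dotsc,E_n$ with $E_a$ a section of $\mathscr K_{q_a}$, and define
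\begin{equation*}
QE_a=q_aE_a,\qquad [E_b,E_c]=\sum_a\gamma^a_{bc}E_a,\qquad \mu^a_{bc}=1+q_a-q_b-q_c.
\end{equation*}
The $q_a$ are constants, $Q$ commutes with $K$, and $Q=K$ at $y_0$. The $E_a$ need not be eigenvectors of $K$ away from $y_0$. Matrix entries are defined by $fE_b=\sum f^a_bE_a$.

By an \emph{$\eta$-patch} we mean a compact neighborhood of $y_0$, equipped with this frame, on which $|K-Q|<\eta$. We write $f=O[\alpha]$ if for all small $\eta$ we have $f\in\A^{\alpha-C\eta}$ on an $\eta$-patch, with $C$ independent of $\eta$. By compactness, a global tensor field belongs to $\A^\alpha$ if and only if it is $O[\alpha]$ about every $y_0$. Formula \eqref{Mellin} with $\partial\Omega=\{|\sigma|=\eta\}$ gives
\begin{equation}\label{Loss}
t^{s(K-Q)}=O[0]\quad\text{uniformly for }|s|\leq2.
\end{equation}

\begin{lemma}\label{Nijenhuis}
If the data are $\eps$-quiescent, then $\gamma^a_{bc}$ vanishes identically near $y_0$ whenever $\mu^a_{bc}<\eps$. Conversely, if for every $y_0$ these $\gamma^a_{bc}$ vanish at $y_0$, then the data are $\eps$-quiescent.
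\end{lemma}

\begin{proof}
Let $\mu^a_{bc}<\eps$. By \eqref{Separated}, $\mathscr K_{q_a}$ is orthogonal to $\mathscr K_{q_b}$ and $\mathscr K_{q_c}$. Hence $B(X,Y,Z)=H([X,Y],Z)$ is a tensor on $\mathscr K_{q_b}\times\mathscr K_{q_c}\times\mathscr K_{q_a}$. Since these bundles are $K$-invariant,
\begin{multline*}
H(N_K(X,Y),Z)=B(KX,KY,Z)-B(KX,Y,KZ)\\-B(X,KY,KZ)+B(X,Y,K^2Z).
\end{multline*}
On eigenvectors $Z,X,Y$ at a point $y$, with eigenvalues $p,p',p''$, this reads
\begin{equation}\label{NvsB}
H(N_K(X,Y),Z)=(p-p')(p-p'')B(X,Y,Z).
\end{equation}
For $y$ near $y_0$ we still have $1+p-p'-p''<\eps$, and the factor is nonzero by \eqref{Separated}. The fibers are spanned by eigenvectors, so both statements follow.
\end{proof}

\begin{remark}\label{Special}
For distinct eigenvalues, \eqref{NvsB} and compactness show that being $\eps$-quiescent for some $\eps$ is the condition on structure functions in \cite[Definition 10]{Rin}. Subcritical data always satisfy it. Now let $n=3$ and $p_1\leq p_2\leq p_3$. By \eqref{Separated} and the skew-symmetry of $N_K$, the only relevant exponent is $1+p_1-p_2-p_3=2p_1$, and $p_1$ is simple where $2p_1<\eps$. So the data are $\eps$-quiescent for some $\eps$ if and only if the plane field orthogonal to the eigenline of $p_1$ is integrable in a neighborhood of $\{p_1\leq0\}$. This is the condition of \cite[Remark 26]{Rin}.
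\end{remark}

The adjoint of an endomorphism $f$ with respect to the metric $t^{2K}$ is
\begin{equation*}
f^\dagger=t^{-2K}f^Tt^{2K},
\end{equation*}
and \eqref{Ansatz} defines a metric $h$ whenever $u^\dagger=u$. Let
\begin{equation*}
\E^\alpha=\{f: f,f^\dagger\in\A^\alpha\},\qquad \cS^\alpha=\{f\in\A^\alpha:f^\dagger=f\},
\end{equation*}
and let $\X^\alpha$ be the space of pairs $U=(u,\psi)$ with $u\in\cS^\alpha$ and $\psi$ a function in $\A^\alpha$. Then $K\in\cS^0$ and $\E^\alpha\E^\beta\subset\E^{\alpha+\beta}$. The indicial operator of the evolution equations will be
\begin{equation*}
\I(u,\psi)=\big(\ddot u+2[K,\dot u]+(\tr\dot u)K,\ \ddot\psi+(\tr\dot u)\Psi\big).
\end{equation*}
Its indicial roots include the numbers $2(p-p')$ with $p,p'\in\spec K_y$. They have both signs and branch as $y$ varies.

\begin{lemma}\label{Spaces}
\begin{enumerate}
\item[(a)] $f\in\E^\alpha$ if and only if $f^a_b=O[\alpha+2(q_b-q_a)_+]$ about every $y_0$.
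\item[(b)] If $f\in\E^\alpha$, then $\dot f\in\E^\alpha$, and $t^{sK}ft^{-sK}\in\A^\alpha$ uniformly for $0\leq s\leq2$.
\item[(c)] For every $\alpha>0$, $\I$ is a bijection of $\X^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(f^\dagger)^T=t^{2K}ft^{-2K}$. By \eqref{Loss}, conjugation by $t^{sK}$ may be replaced by conjugation by $t^{sQ}$, which multiplies $f^a_b$ by $t^{s(q_a-q_b)}$. This gives (a) and (b).

By (a), $X_0$ is a bijection of $\E^\alpha$ when $\alpha>0$. So is its conjugate by the involution $\dagger$, which by direct computation is $X_0+2\ad K$. The two operators commute. Their product $\I_0=X_0(X_0+2\ad K)$ therefore commutes with $\dagger$ and is a bijection of $\cS^\alpha$.

If $\I(u,\psi)=(f_1,f_2)$, then $x=\tr u$ solves $X_0(X_0+1)x=\tr f_1$. This determines $x\in\A^\alpha$, and then
\begin{equation*}
u=\I_0^{-1}(f_1-\dot xK),\qquad \psi=X_0^{-2}(f_2-\dot x\Psi).
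\end{equation*}
Conversely, define $x,u,\psi$ by these equations. Then $\tr\ddot u=\tr f_1-\dot x=\ddot x$, so $\tr u=x$ and $(u,\psi)$ is a solution.
\end{proof}

\section{Curvature}\label{sec-Curvature}

Through \eqref{Ansatz} we regard $\cR=(\cR_1,\cR_2)$ as a function of $U=(u,\psi)$.

\begin{theorem}\label{Curvature}
Suppose the data are $\eps$-quiescent. If $U\in\X^{2\eps}$, then $\cR(U)\in\A^{2\eps}$. If also $U-U'\in\X^\alpha$ with $\alpha\geq2\eps$, then $\cR(U)-\cR(U')\in\A^{\alpha+2\eps}$. The same holds when all spaces are defined with $\A_r$ in place of $\A$.
\end{theorem}

\begin{proof}
No $t$-derivatives occur in $\cR$ or in the argument below, so the last assertion needs no separate proof.

We have $\varphi\in\A^0$ and $t^2h^{-1}=e^{-2u}t^{2-2K}\in\A^{2\eps}$. By \eqref{Standing}, $t^2V^{(k)}(\varphi)\in\A^{2\eps}$ for all $k$. The volume density of $h$ relative to $H$ is $te^{\tr u}$, so
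\begin{equation*}
t^2\Delta_h\varphi=e^{-\tr u}\Div_H\big(e^{\tr u}\,t^2h^{-1}\grad_H\varphi\big).
\end{equation*}
Both claims follow for the terms involving $\varphi$. It remains to treat $t^2\Ric(h)^\sharp$.

On a patch let
\begin{equation*}
S=e^{-u}t^{Q-K},\qquad Y_a=SE_a,\qquad e_a=t^{-q_a}Y_a=e^{-u}t^{-K}E_a.
\end{equation*}
The frame $e_a$ is $h$-orthonormal because $u^\dagger=u$. Since $e^{\pm u}\in\cS^0$ and $t^{Q-K}$ preserves each $\mathscr K_q$, Lemma~\ref{Spaces}(a) and \eqref{Loss} give
\begin{equation}\label{SBound}
S^a_b,\ (S^{-1})^a_b=O[2(q_b-q_a)_+].
\end{equation}
The structure functions of the frame $Y_a$ are
\begin{equation}\label{lambda}
\lambda^a_{bc}=\sum_{i,j,k}(S^{-1})^a_iS^j_bS^k_c\,\gamma^i_{jk}+\sum_{i,j}(S^{-1})^a_i\big(S^j_b\,E_jS^i_c-S^j_c\,E_jS^i_b\big).
\end{equation}
We claim that
\begin{equation}\label{TwoBounds}
\lambda^a_{bc}=O[0],\qquad \Lambda^a_{bc}:=t^{2\mu^a_{bc}}\lambda^a_{bc}=O[2\eps].
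\end{equation}
The first bound is immediate from \eqref{SBound} and does not use quiescence. For the second, use $x_+\geq x$ in \eqref{SBound}. A term of the first sum in \eqref{lambda} then has exponent at least
\begin{equation*}
2(q_i-q_a)+2(q_b-q_j)+2(q_c-q_k)=2\mu^i_{jk}-2\mu^a_{bc},
\end{equation*}
and by Lemma~\ref{Nijenhuis} it vanishes unless $\mu^i_{jk}\geq\eps$. A term of the second sum has exponent at least
\begin{equation*}
2(q_b+q_c-q_a-q_j)=2(1-q_j)-2\mu^a_{bc},
\end{equation*}
and $1-q_j\geq\eps$. This proves \eqref{TwoBounds}.

Let $c^a_{bc}=t^{q_a-q_b-q_c}\lambda^a_{bc}$ be the structure functions of $e_a$, and put $z_b=\sum_jc^j_{jb}$ and $\zeta_b=\sum_j\lambda^j_{jb}$. The Ricci tensor in an orthonormal frame is given by the standard formula
\begin{multline*}
\Ric(e_a,e_b)=\tfrac12(e_j+z_j)(c^a_{jb}+c^b_{ja})-\tfrac12(e_az_b+e_bz_a)\\
-\tfrac12c^k_{aj}(c^k_{bj}+c^j_{bk})+\tfrac14c^a_{jk}c^b_{jk},
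\end{multline*}
with summation over $j$ and $k$. The $(a,b)$ entry of $S^{-1}t^2\Ric(h)^\sharp S$ is $t^{2+q_b-q_a}\Ric(e_a,e_b)$. Since the $q_a$ are constant, this equals
\begin{equation}\label{RicciFormula}
\begin{split}
&\tfrac12t^{2-2q_j}(Y_j+\zeta_j)\lambda^a_{jb}+\tfrac12(Y_j+\zeta_j)\Lambda^b_{ja}-\tfrac12t^{2-2q_a}(Y_a\zeta_b+Y_b\zeta_a)\\
&\qquad-\tfrac12\Lambda^k_{aj}\lambda^k_{bj}-\tfrac12t^{2-2q_a}\lambda^k_{aj}\lambda^j_{bk}+\tfrac14\lambda^a_{jk}\Lambda^b_{jk}.
\end{split}
\end{equation}
Every term contains a factor $\Lambda$ or $t^{2-2q}$, which is $O[2\eps]$, and its other factors are $O[0]$. Hence $t^2\Ric(h)^\sharp\in\A^{2\eps}$.

If $u-u'\in\cS^\alpha$, then $e^{\pm u}-e^{\pm u'}\in\cS^\alpha$. The differences of the matrices $S^{\pm1}$ therefore satisfy \eqref{SBound} with $\alpha$ added to the exponent. The expressions \eqref{lambda} and \eqref{RicciFormula} are sums of terms multilinear in $S$ and $S^{-1}$. Changing one factor at a time, we see that the differences of $\lambda$, of $\Lambda$ and of $t^2\Ric(h)^\sharp$ gain $\alpha$ as well.
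\end{proof}

For later use we record the trace of \eqref{RicciFormula}:
\begin{equation}\label{ScalarFormula}
\begin{split}
t^2\Scal(h)={}&-\frac14\sum_{a,b,c}\big(t^{\mu^a_{bc}}\lambda^a_{bc}\big)^2\\
&-\sum_at^{2-2q_a}\Big(2Y_a\zeta_a+\zeta_a^2+\frac12\sum_{j,k}\lambda^k_{aj}\lambda^j_{ak}\Big).
\end{split}
\end{equation}
The second line is $O[2\eps]$ whether or not the data are quiescent.

\section{Formal solutions}\label{sec-Formal}

For $U\in\X^{2\eps}$ the metric \eqref{Ansatz} has
\begin{equation}\label{AFormula}
A=e^{-2u}Ke^{2u}+\tfrac12e^{-2u}X_0e^{2u}\in K+\E^{2\eps},\qquad t\theta=\tr A=1+\tr\dot u.
\end{equation}

\begin{lemma}\label{Limits}
Let $U\in\X^{2\eps}$. Then $\cH-H$, $\cK-K$, $\Phi_t-\Phi$ and $\Psi_t-\Psi$ belong to $\A^{2\eps}$. Modulo $\A^{2\eps}$,
\begin{equation}\label{LeadingConstraints}
\begin{aligned}
t^2\rho&\equiv1-\tr K^2-\Psi^2,\\
tJ&\equiv\Div_HK-\Psi\,d\Phi-\tfrac12(\log t)\,d(\tr K^2+\Psi^2).
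\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{AFormula} we have $\cK-K\in\E^{2\eps}$. The claims about $\Phi_t$, $\Psi_t$ and $\rho$ follow from \eqref{AFormula} and \eqref{Ray}. Next,
\begin{equation*}
\cH=e^{2u^T}\,t^{2K}t^{-2\cK}\,(t\theta)^{2\cK}.
\end{equation*}
The function $\Gamma(s)=t^{sK}t^{-s\cK}$ solves
\begin{equation*}
\partial_s\Gamma=(\log t)\,t^{sK}(K-\cK)t^{-sK}\,\Gamma,\qquad\Gamma(0)=1.
\end{equation*}
By Lemma~\ref{Spaces}(b) the coefficient is in $\A^{2\eps}$ uniformly for $0\leq s\leq2$. Hence $\Gamma(2)-1$ and $\cH-H$ are in $\A^{2\eps}$.

Since $A$ is $h$-selfadjoint, for a vector field $v$ on $\Y$ we have
\begin{equation*}
(\Div_hA)(v)=(\Div_HA)(v)+(Av)(\tr u)-\tfrac12\tr(A\,h^{-1}D_vh).
\end{equation*}
Write $e^{2u}Ae^{-2u}=K+f$ with $f\in\E^{2\eps}$. Modulo $\A^{2\eps}$, Duhamel's formula gives
\begin{align*}
\tr(A\,h^{-1}D_vh)&\equiv\tr\big((K+f)\,t^{-2K}D_vt^{2K}\big)\\
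&=\log t\int_0^2\tr\big((K+t^{sK}ft^{-sK})D_vK\big)\,ds\equiv(\log t)\,v(\tr K^2),
\end{align*}
where the last step uses Lemma~\ref{Spaces}(b). Substitution in \eqref{Mom} completes the proof.
\end{proof}

Define
\begin{equation*}
\F(U)=\big(e^{2u}\,t^2\Ein^\sharp,\ t^2(V'(\varphi)-\Box_g\varphi)\big).
\end{equation*}
The first component is fixed by $\dagger$, because $t^{2K}e^{2u}\Ein^\sharp=h\Ein^\sharp$ is symmetric.

\begin{theorem}\label{Formal}
Suppose the data are $\eps$-quiescent. There is $U\in\X^{2\eps}$ such that $\F(U)$ is flat, and any two such $U$ differ by a flat term. If \eqref{Constraints} holds, then all components of $\Ein(g,\varphi)$ are flat.
\end{theorem}

\begin{proof}
By \eqref{Evol1}, \eqref{Evol2} and \eqref{AFormula}, $\F(U)$ is the sum of $(e^{2u}\cR_1,\cR_2)$ and
\begin{equation*}
\big(e^{2u}(\dot A+(\tr\dot u)A),\ \ddot\psi+(\tr\dot u)(\Psi+\dot\psi)\big).
\end{equation*}
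The latter is a smooth function of $(y,U,\dot U,\ddot U)$ that vanishes when $U=0$. Its linear part is $\I U$, since that of $A-K$ is $\dot u+2[K,u]$. Taylor's formula and Theorem~\ref{Curvature} show that $\F$ maps $\X^{2\eps}$ to itself, and that for $U,U'\in\X^{2\eps}$ and $\alpha\geq2\eps$,
\begin{equation}\label{Gain}
U-U'\in\X^\alpha\implies\F(U)-\F(U')-\I(U-U')\in\X^{\alpha+2\eps}.
\end{equation}

Set $U_0=0$ and $U_{j+1}=U_j-\I^{-1}\F(U_j)$. By \eqref{Gain} and Lemma~\ref{Spaces}(c), both $\F(U_j)$ and $U_{j+1}-U_j$ lie in $\X^{2(j+1)\eps}$. Let $\chi$ be a cutoff function equal to $1$ near $0$. If $t_j\to0$ fast enough, the Borel sum $U=\sum_j\chi(t/t_j)(U_{j+1}-U_j)$ satisfies $U-U_j\in\X^{2(j+1)\eps}$ for all $j$. Then $\F(U)$ is flat by \eqref{Gain}. If $\F(U')$ is also flat, then \eqref{Gain} and Lemma~\ref{Spaces}(c) improve $U-U'\in\X^\alpha$ to $U-U'\in\X^{\alpha+2\eps}$, so $U-U'$ is flat.

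By the Bianchi identity, the divergence of $\Ein-\frac12(\tr_g\Ein)g$ is $(V'(\varphi)-\Box_g\varphi)\,d\varphi$. This is flat, as is $\Ein^\sharp$. So, modulo flat terms,
\begin{equation*}
\partial_t\rho+2\theta\rho\equiv2\Div_hJ,\qquad\partial_tJ+\theta J\equiv\tfrac12d\rho.
\end{equation*}
With $\nu=te^{\tr u}$ these become
\begin{equation*}
X_0(\nu^2\rho)\equiv2e^{\tr u}\Div_H(t^2h^{-1}\,\nu J),\qquad X_0(\nu J)\equiv\tfrac12e^{\tr u}\,d(e^{-2\tr u}\,\nu^2\rho).
\end{equation*}
Suppose $\nu^2\rho,\nu J\in\A^\alpha$ with $\alpha>0$. Since $t^2h^{-1}\in\A^{2\eps}$, the first equation gives $\nu^2\rho\in\A^{\alpha+2\eps}$, and the second then gives $\nu J\in\A^{\alpha+2\eps}$. By \eqref{Constraints} and \eqref{LeadingConstraints} we may start with $\alpha=2\eps$. Hence $\rho$ and $J$ are flat.
\end{proof}

\section{Existence}\label{sec-Existence}

Suppose the data are $\eps$-quiescent. Fix $(u,\psi)\in\X^{2\eps}$, let $(\hat g,\hat\varphi)$ be given by \eqref{Ansatz}, and let $\hat\nabla$ and $\hat R$ be the connection and curvature of $\hat g$. Let $\B$ be the class of $t$-dependent fields $f$ on $\Y$ with all $X_0^jD^kf$ bounded. It contains $\A^\alpha$ for every $\alpha>0$.

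The endomorphism $P=e^{-u}t^{1-K}\in\A^\eps$ maps $E_a$ to $te_a$. Choose vector fields $v_1,\dotsc,v_m$ on $\Y$ with $H^{-1}=\sum v_j\otimes v_j$ and put $X_j=Pv_j$. Then
\begin{equation*}
t^2\hat g^{-1}=-X_0\otimes X_0+\sum_{j\geq1}X_j\otimes X_j.
\end{equation*}
The structure functions $t^{\mu^a_{bc}}\lambda^a_{bc}$ of the frame $te_a$ are $O[\eps]$. This follows from the first bound in \eqref{TwoBounds} if $\mu^a_{bc}\geq\eps$, and from the second otherwise. Also, by Lemma~\ref{Spaces}(b),
\begin{equation*}
P^{-1}\dot P=1-K+t^K(e^uX_0e^{-u})t^{-K}\in\B.
\end{equation*}
Consequently
\begin{equation}\label{Commutators}
[X_i,X_j]=\sum_{l\geq1}k^l_{ij}X_l,\qquad k^l_{ij}\in\B,\quad 0\leq i,j\leq m.
\end{equation}

We identify the tangent bundle of spacetime with the pullback of $\R\oplus T\Y$ by $(x,v)\mapsto xX_0+Pv$, and likewise for tensor bundles. For spacetime tensors, norms and the class $\B$ refer to this identification, and the $X_i$ act through the pullback of $D$. Flatness is unaffected, since $P^{-1}\in\A^{-N}$ for some $N$. The tensors $t^{-2}\hat g$, $t^2\hat g^{-1}$ and $dt/t$ are in $\B$. By \eqref{Commutators} and the Koszul formula, $\hat\nabla_{X_i}-X_i$ is an endomorphism of class $\B$. So $\hat\nabla$ preserves $\B$, and
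\begin{equation}\label{Bounded}
\hat R\ \text{(as a $(1,3)$-tensor)},\quad d\hat\varphi,\quad t^2V^{(k)}(\hat\varphi)\quad\text{belong to }\B.
\end{equation}
Here and in the rest of the section $d$ is the spacetime differential.

Call a function of $(t,y)$ and a fiber variable $w$ \emph{tempered} if for some $N$ it is smooth on $\{|w|\leq t^N\}$ and each of its derivatives is bounded there by some power of $1/t$. We omit $(t,y)$ from the notation, and write $G'$ for the fiber derivative of $G$.

\begin{theorem}\label{FlatSolutions}
For a section $w$ of a sum of tensor bundles, consider either of the equations
\begin{equation*}
\textup{(i)}\quad t^2\tr_{g(w)}\hat\nabla^2w=G(w,\hat\nabla w),\qquad\qquad\textup{(ii)}\quad X_0^2w=G(w,X_0w).
\end{equation*}
Suppose that the inverse metric $g(w)^{-1}$ and $G$ are tempered, that $g(0)-\hat g$ and $G(0)$ are flat, and that $G'(0)\in\B$. Then the equation has exactly one flat solution, as a germ at $t=0$.
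\end{theorem}

We postpone the proof to the end of the section and first construct the development.

\begin{proof}[Proof of existence in Theorem~\ref{Main}]
Assume \eqref{Constraints} and take for $(\hat g,\hat\varphi)$ the formal solution of Theorem~\ref{Formal}. For a metric $g$ let $\xi=\tr_g(\nabla^g-\hat\nabla)$, a vector field, and consider
\begin{equation}\label{Reduced}
\Ein(g,\varphi)-\tfrac12\mathcal L_\xi g=0,\qquad t^2(\Box_g\varphi-V'(\varphi))=0.
\end{equation}
We have $\Box_g\varphi=\tr_g\hat\nabla^2\varphi-\xi\varphi$, and the usual computation \cite{DeT} gives
\begin{equation*}
\Ric(g)-\tfrac12\mathcal L_\xi g=-\tfrac12\tr_g\hat\nabla^2g+g^{-1}*g*\hat R+g^{-1}*g^{-1}*\hat\nabla g*\hat\nabla g,
\end{equation*}
where $*$ denotes sums of contractions. Put $g=\hat g+t^2w_1$, with $w_1$ symmetric, and $\varphi=\hat\varphi+w_2$. Then \eqref{Reduced} is an equation of type (i) for $(w_1,w_2)$. The term $G(0)$ is flat by Theorem~\ref{Formal}. The coefficients of $G'(0)$ are contractions of $t^{-2}\hat g$, $t^2\hat g^{-1}$, $dt/t$, the tensors \eqref{Bounded} and their covariant derivatives, so they are in $\B$. We obtain a solution $(g,\varphi)$ of \eqref{Reduced} that differs from $(\hat g,\hat\varphi)$ by a flat term.

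For this solution $\xi$ is flat. The Bianchi identity gives $\Box_g\xi+\Ric(g)^\sharp\xi=0$, a linear homogeneous equation of type (i). By uniqueness $\xi=0$, so $(g,\varphi)$ solves \eqref{Einstein}.

It remains to restore the Gaussian form. For a vector field $Z=Z^0\partial_t+Z'$, with $Z'$ tangent to $\Y$, let
\begin{equation*}
F_Z(t,y)=(t+Z^0,\exp^H_yZ').
\end{equation*}
If $Z$ is flat, then $F_Z$ extends smoothly by the identity to $t\leq0$. It is therefore a germ of a diffeomorphism. Pulling back by it or by its inverse changes a tensor of class $\A^{-N}$ by a flat term.

We require the curves $t\mapsto F_Z(t,y)$ to be geodesics of $g$. Multiply their acceleration by $t^2$ and apply the inverse of the fiber derivative of $Z\mapsto F_Z$. The result is an equation of the form (ii) with $G$ tempered. If $g$ is replaced by $\hat g$, then $Z=0$ is a solution, and the linearization there is the Jacobi operator
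\begin{equation*}
Z\mapsto\hat\nabla_{X_0}\hat\nabla_{X_0}Z-\hat\nabla_{X_0}Z+\hat R(Z,X_0)X_0,
\end{equation*}
whose coefficients are in $\B$. Passing from $\hat g$ to $g$ changes $G(0)$ and $G'(0)$ by flat terms. So there is a flat solution $Z$.

The metric $g_1=F_Z^*g$ differs from $\hat g$ by a flat term, and its $t$-lines are geodesics. Hence $g_1(\partial_t,\partial_t)$ is independent of $t$ and equals $-1$. It follows that $g_1(\partial_t,v)$ is independent of $t$ for each vector field $v$ on $\Y$; being flat, it vanishes. Thus $(g_1,F_Z^*\varphi)$ has the form \eqref{Ansatz}, with $(u,\psi)$ changed by a flat term. By Lemma~\ref{Limits} it is a development with rate $2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FlatSolutions}]
We first reduce to a system
\begin{equation}\label{SymHyp}
M^0(w)X_0w=\sum_{j\geq1}M^j(w)X_jw+G(w)
\end{equation}
in which the $M^i$ are symmetric, $M^i$ and $G$ are tempered, $M^0(0)-1$ and $G(0)$ are flat, and $M^j(0),G'(0)\in\B$. In case (ii) take $(w,X_0w)$ as the unknown. In case (i) write $t^2g(w)^{-1}=\sum a^{ij}(w)X_i\otimes X_j$, with $a$ symmetric and tempered and $a(0)-\operatorname{diag}(-1,1,\dotsc,1)$ flat. For $w$ and $w_i=X_iw$ we get
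\begin{gather*}
X_0w=w_0,\qquad -a^{00}X_0w_0=2a^{0j}X_jw_0+a^{ij}X_iw_j+G_1(w,w_0,\dotsc,w_m),\\
a^{ij}X_0w_j=a^{ij}(X_jw_0+k^l_{0j}w_l),
\end{gather*}
where $i,j,l\geq1$ and repeated indices are summed. This is a system \eqref{SymHyp}. Conversely, for a flat solution of it, the differences $r_j=w_j-X_jw$ are flat and satisfy $X_0r_j=k^l_{0j}r_l$. They vanish by Gronwall's inequality.

After increasing $N$ we may assume $\frac12\leq M^0\leq2$ on $\{|w|\leq t^N\}$. Let $B^j=(M^0)^{-1}M^j$ and $f=M^0(0)^{-1}G(0)$. For a word $\omega$ in the letters $1,\dotsc,m$ let $X^\omega$ be the corresponding product, and set
\begin{equation*}
\|w\|_k^2=\sum_{|\omega|\leq k}\|X^\omega w\|_{L^2}^2,\qquad \mathcal N_k=\sum_{|\omega|\leq k}(M^0(w)X^\omega w,X^\omega w)_{L^2}.
\end{equation*}
These are taken at fixed $t$ with the volume form of $H$. The ordinary Sobolev norm of order $k$ is at most a power of $1/t$ times $\|w\|_k$.

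Divide \eqref{SymHyp} by $M^0$ and apply $X^\omega$, $|\omega|\leq k$. Using \eqref{Commutators}, the boundedness of the curvature of $D$, and Taylor's formula in $w$, we find that
\begin{equation*}
\Big(X_0-\sum_jB^j(w)X_j\Big)X^\omega w-X^\omega f
\end{equation*}
is a sum of terms of two kinds. Those of the first kind are linear in the $X^{\omega'}w$, $|\omega'|\leq k$, with coefficients in $\B$. Those of the second kind are a tempered function times at least two factors $X^{\omega'}w$, each with $|\omega'|\leq k$, of total length at most $k+1$. In such a term all factors but the longest have length at most $(k+1)/2$. If $k\geq k_0:=n+5$, Sobolev embedding bounds these factors pointwise by a power of $1/t$ times $\|w\|_{k-1}$.

Hence for each $k\geq k_0$ there is $N_k$ with the following property. On any time interval on which $\|w\|_{k-1}\leq c\,t^{N_k}$, the terms of both kinds have $L^2$ norm at most $C\|w\|_k$, and the $X_i(M^i(w))$ are bounded; for $i=0$ the equation is used to express $X_0w$. The $X_j$ have bounded divergence, so integration by parts gives
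\begin{equation*}
X_0\mathcal N_k\leq C\mathcal N_k+C\|f\|_k^2,
\end{equation*}
with $C$ depending only on $k$ and $c$. If the interval begins at $t_*$ and $w(t_*)=0$, then
\begin{equation}\label{Energy}
\mathcal N_k(t)\leq C\int_0^t(t/\tau)^C\|f(\tau)\|_k^2\,\frac{d\tau}\tau.
\end{equation}
The right-hand side is independent of $t_*$ and vanishes to infinite order at $t=0$.

For $t_*>0$ solve \eqref{SymHyp} forward in time with $w(t_*)=0$. A quasilinear symmetric hyperbolic system has a smooth local solution, which continues as long as its $C^1$ norm is bounded and its values stay in a compact subset of the domain of the coefficients \cite[Chapter 16]{Taylor}. Take $N_{k_0}$ so large that $\|w\|_{k_0-1}\leq t^{N_{k_0}}$ implies $|w|\leq t^N/2$. If $T$ is small, then \eqref{Energy} with $k=k_0$ and $c=1$ improves this bound to $\|w\|_{k_0}\leq\frac12t^{N_{k_0}}$ for $t\leq T$. So the solution exists on $[t_*,T]$, with $T$ independent of $t_*$.

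By induction \eqref{Energy} holds on $[t_*,T]$ for every $k$, since the estimate for $k-1$ supplies a constant $c$ for $k$ that is independent of $t_*$. As $t_*\to0$, a subsequence of these solutions converges with all derivatives on compact subsets of $(0,T]\times\Y$. The spatial derivatives of the limit vanish to infinite order at $t=0$, and by the equation so do its time derivatives.

Finally, the difference $v$ of two flat solutions $w,w'$ satisfies
\begin{equation*}
\Big|M^0(w)X_0v-\sum_jM^j(w)X_jv\Big|\leq C|v|.
\end{equation*}
Its energy $\mathcal N=(M^0(w)v,v)_{L^2}$ therefore obeys $X_0\mathcal N\leq C\mathcal N$. So $t^{-C}\mathcal N$ is nonincreasing and tends to $0$ as $t\to0$, whence $v=0$.
\end{proof}

\section{Necessity and uniqueness}\label{sec-Necessity}

\begin{theorem}\label{Necessity}
Suppose that data satisfying \eqref{Standing} have a development with rate $2\eps$. Then they are $\eps$-quiescent and satisfy \eqref{Constraints}, and the development has the form \eqref{Ansatz} with $(u,\psi)\in\X^{2\eps}$.
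\end{theorem}

\begin{proof}
\emph{The mean curvature.} Let $\nu$ be the volume density of $h$ relative to $H$. Since $\tr\cK=1$, the density of $\cH$ is $\theta\nu=\partial_t\nu$. So $\partial_t\nu\in1+\A^{2\eps}_0$, and $\nu\to0$ because $\theta\to\infty$. Integrating, we get $\nu/t\in1+\A_0^{2\eps}$ and hence $t\theta\in1+\A_0^{2\eps}$. Define $\psi$ by \eqref{Ansatz}. From $A=t\theta\cK$, $\varphi=\Phi_t-\Psi_t\log\theta$ and $\dot\varphi=t\theta\Psi_t$ we obtain
\begin{equation*}
A-K,\ \psi,\ \dot\psi\in\A_0^{2\eps}.
\end{equation*}

\emph{The metric.} We show that $t^{-2K}h\in1+\A^{2\eps}_0$, starting with asymptotic integration in the manner of Levinson. Fix $y_0$ and work in an orthonormal frame near it. Choose $\alpha\in(0,2\eps)$ with $-\alpha\notin\spec(2\ad K_{y_0})$. The matrix $\Gamma=t^{2K}(1+r)$ solves $\dot\Gamma=2\Gamma A$ if and only if
\begin{equation}\label{Levinson}
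(X_0+2\ad K_{y_0})r=2[K_{y_0}-K,r]+2r(A-K)+2(A-K).
\end{equation}
Consider the Banach space of continuous matrix functions on $(0,T]$ with norm $\sup t^{-\alpha}|r|$. On it the operator on the left has a right inverse whose norm is bounded independently of $T$. Indeed, on the eigenspace of $2\ad K_{y_0}$ with eigenvalue $\ell$ one takes $\int^t(\tau/t)^\ell f(\tau)\,d\tau/\tau$, with lower limit $0$ if $\ell+\alpha>0$ and $T$ otherwise. The part of the right side that is linear in $r$ has small norm when $T$ is small and $y$ is near $y_0$, and the right side depends smoothly on $y$ in this Banach space. A Neumann series thus gives a solution $r\in\A_0^\alpha$ of \eqref{Levinson} near $y_0$. Since $\dot h=2hA$ as well,
\begin{equation}\label{hC}
h=\Xi\,t^{2K}(1+r)
\end{equation}
with $\Xi$ smooth and independent of $t$.

Now fix one point $y$ near $y_0$. Let $\Pi_j$ be the eigenprojections of $K_y$, and let $\Pi_j(t)$ be the total projections of $\cK(t,y)$ for small discs about the same eigenvalues. For every $\beta<2\eps$ the matrix $\Theta=\sum_j\Pi_j(t)\Pi_j$ is $1+O(t^\beta)$. The matrix $\Theta^{-1}\cK\Theta=K_y+O(t^\beta)$ preserves the eigenspaces of $K_y$, so it commutes with $K_y$. It follows that at $y$
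\begin{equation*}
h=\cH\,\theta^{-2\cK}=(1+O(t^\alpha))\,t^{2K}\,(1+O(t^\alpha)).
\end{equation*}
Comparison with \eqref{hC} gives
\begin{equation*}
(1+O(t^\alpha))\,\Xi=1+t^{2K}O(t^\alpha)t^{-2K}.
\end{equation*}
Let $t\to0$ in an eigenbasis of $K_y$, with eigenvalues $p_a$. We find that $(\Xi-1)^a_b=0$ whenever $\alpha+2(p_a-p_b)>0$.

Thus at each point the smooth section $\Xi-1$ is a sum of eigenvectors of $L=-2\ad K$ with eigenvalues at least $\alpha$. Lemma~\ref{Pointwise} gives $t^{-2K}(\Xi-1)t^{2K}\in\A^\alpha$, and by \eqref{hC}, $t^{-2K}h\in1+\A_0^\alpha$ near $y_0$. Since $\alpha$ can be taken arbitrarily close to $2\eps$, the claim follows. The endomorphism $t^{-2K}h$ is fixed by $\dagger$, so $u=\frac12\log(t^{-2K}h)$ satisfies $u^\dagger=u$ and $u\in\A_0^{2\eps}$.

\emph{Quiescence.} By \eqref{Ray}, $X_0\tr A$ tends to $1-\tr K^2-\Psi^2$. The limit is zero because $\tr A$ is bounded. This is the first equation in \eqref{Constraints}. Now \eqref{Ham} gives $t^2\Scal(h)\in\A_0^{2\eps}$. Take a patch centered at $y_0$. The first line of \eqref{ScalarFormula} is a negative sum of squares, so
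\begin{equation*}
t^{\mu^a_{bc}}\lambda^a_{bc}(t,y_0)=O(t^\beta)\quad\text{for every }\beta<\eps.
\end{equation*}
Suppose $\mu^a_{bc}<\eps$. Then $\lambda^a_{bc}(t,y_0)\to0$. On the other hand $K=Q$ at $y_0$, so there
\begin{equation*}
S^a_b=\delta^a_b+O(t^\eps),\qquad E_jS^a_b=-(\log t)E_jK^a_b+O(t^\eps).
\end{equation*}
By \eqref{lambda}, at $y_0$,
\begin{equation*}
\lambda^a_{bc}=\gamma^a_{bc}-(\log t)(E_bK^a_c-E_cK^a_b)+o(1).
\end{equation*}
The entries $K^a_b$ and $K^a_c$ vanish identically, because $q_a\neq q_b,q_c$ by \eqref{Separated}. Hence $\gamma^a_{bc}(y_0)=0$, and the data are $\eps$-quiescent by Lemma~\ref{Nijenhuis}.

\emph{Time derivatives.} Suppose that $u$, $A-K$, $\psi$, $\dot\psi$ belong to $\A_j^{2\eps}$, as we know for $j=0$. Then $\cR\in\A_j^{2\eps}$ by Theorem~\ref{Curvature}. Equations \eqref{Evol1}, \eqref{Evol2} and
\begin{equation*}
X_0e^{2u}=2e^{2u}(A-K)+2[e^{2u}-1,K]
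\end{equation*}
show that the four quantities belong to $\A^{2\eps}_{j+1}$. So $(u,\psi)\in\X^{2\eps}$. The second equation in \eqref{Constraints} now follows from \eqref{LeadingConstraints} and $J=0$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem~\ref{Main}]
Let $(g_1,\varphi_1)$ and $(g_2,\varphi_2)$ be developments of the same data. Choose $\eps$ so that both have rate $2\eps$. By Theorems~\ref{Necessity} and~\ref{Formal} their difference is flat. We apply Section~\ref{sec-Existence} with $(\hat g,\hat\varphi)=(g_1,\varphi_1)$.

Require $F_Z$ to be a wave map from $g_2$ to $g_1$. Treating the tension field as we treated the acceleration in Section~\ref{sec-Existence}, we obtain an equation of type (i) for $Z$, with $g(w)=g_2$. If $g_2$ is replaced by $g_1$, then $Z=0$ is a solution, and the linearization there is $t^2(\Box_{g_1}Z+\Ric(g_1)^\sharp Z)$. Since $g_2-g_1$ is flat, Theorem~\ref{FlatSolutions} applies and gives a flat solution $Z$.

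Let $(g,\varphi)$ be the pushforward of $(g_2,\varphi_2)$ by $F_Z$. The identity is a wave map from $g$ to $g_1$, which means that $\xi=0$. So $(g,\varphi)$ and $(g_1,\varphi_1)$ both solve \eqref{Reduced}, and their difference is flat. By Theorem~\ref{FlatSolutions} they are equal.

Thus $F_Z$ is an isometry from $g_2$ to $g_1$, and the curves $t\mapsto F_Z(t,y)$ are geodesics of $g_1$. This equation, of type (ii), also has the flat solution $0$. Hence $Z=0$, and the two developments agree near $t=0$.
\end{proof}

All parts of Theorem~\ref{Main} have now been proved.

\section{Example}\label{sec-Example}

We construct explicit vacuum data on $\Y=\mathbb S^1\times\mathbb S^2$, with $V=0$ and $\Phi=\Psi=0$. Let $x$ be the coordinate on the circle and $g_{\mathbb S}$ the round metric. In this section $\nabla$, $\Delta$ and $d$ act on the sphere only. For $f\in C^\infty(\Y)$ put
\begin{equation*}
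a=1-\tfrac16(\Delta f+2f),\qquad b=a^{-1}\big(\nabla^2f-\tfrac12(\Delta f)g_{\mathbb S}\big).
\end{equation*}
We regard $b$ as a trace-free endomorphism of $T\mathbb S^2$, with eigenvalues $\pm\beta$, $\beta\geq0$. Assume that $a>0$ and $\beta<3$, as is the case when $f$ is small in $C^2$.

Let $H_0=a^2dx^2+g_{\mathbb S}$. Let $\tau$ be the trace-free endomorphism equal to $-2$ on $\partial_x$ and to $1+b$ on $T\mathbb S^2$. The $x$-component of $\Div_{H_0}\tau$ is $-2\partial_xa/a+2\partial_xa/a=0$. On the unit sphere the divergence of the trace-free Hessian of $f$ is $\frac12d(\Delta f+2f)=-3\,da$, so the tangential component is
\begin{equation*}
a^{-1}\big(3\,da+\Div_{g_{\mathbb S}}(ab)\big)=0.
\end{equation*}
Now define
\begin{equation*}
\varrho=\big(\tfrac32\tr\tau^2\big)^{1/6},\qquad H=\varrho^2H_0,\qquad K=\tfrac13+\varrho^{-3}\tau.
\end{equation*}
Then $\tr K=\tr K^2=1$, and $\Div_HK=0$ by the conformal covariance of the divergence on trace-free symmetric tensors. The Kasner exponents are
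\begin{equation*}
p_1=\frac13-\frac{2}{\sqrt{9+3\beta^2}},\qquad p_2,\,p_3=\frac13+\frac{1\mp\beta}{\sqrt{9+3\beta^2}}.
\end{equation*}
Since $\beta<3$, the smallest is simple. This excludes $(0,0,1)$, so \eqref{Standing} holds. The plane field orthogonal to the eigenline of $p_1$ is tangent to the spheres. By Remark~\ref{Special} and Theorem~\ref{Main}, every such $f$ determines a unique smooth vacuum development.

For $f=0$ the data are those of a Schwarzschild interior, made periodic in the direction of its translational Killing field. No symmetry or analyticity is required of $f$; it may, for instance, be supported in a small ball. On each sphere $\{x\}\times\mathbb S^2$ the tensor $b$ has a zero, since otherwise its eigenspaces would form a line field. The exponents $(-\frac13,\frac23,\frac23)$ are therefore attained on every sphere, and unless $b$ vanishes identically their multiplicity changes along $\Y$.

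\end{document}
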